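\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\usepackage[OT2,T1]{fontenc}
\DeclareSymbolFont{cyrletters}{OT2}{wncyr}{m}{n}
\DeclareMathSymbol{\Sha}{\mathalpha}{cyrletters}{"58}
\newcommand{\defi}[1]{\textsf{#1}}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\PP}{\mathbb P}
\newcommand{\OO}{\mathcal O}
\newcommand{\q}{\mathfrak q}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\HH}{H}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\lcm}{lcm}
\newtheorem{Theorem}{Theorem}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Corollary}[Theorem]{Corollary}
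\newtheorem{Remark}[Theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{Zero-cycles of equal degree can be defined over the same fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X_1,\dots,X_r$ be geometrically simply connected smooth projective varieties over a number field, each with a zero-cycle of degree $1$ over every completion. Assume that the Brauer-Manin obstruction is the only one for torsors under abelian varieties. We prove that any zero-cycles of equal degree on the $X_i$ are, up to rational equivalence, the projections of a single zero-cycle on the product. This gives an analogue for Chow groups of the norm theorem of Kato and Saito. It also shows that the index of the product is the least common multiple of the indices of the factors. There is no restriction on dimension, Kodaira dimension or Brauer group.
\end{abstract}

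\maketitle

\section{Introduction}

Throughout, a \defi{variety} is smooth, projective and geometrically integral, and $k$ is a number field. The \defi{index} $\ind X$ of a variety $X$ is the least positive degree of a zero-cycle on $X$. We say that $X/k$ has \defi{local index $1$} if $\ind X_{k_v}=1$ for all places $v$. This holds if $X$ has an adelic point.

Conjectures of Colliot-Th\'el\`ene and Sansuc and of Kato and Saito (see \cite{CT}) predict that the Brauer group controls the passage from local to global zero-cycles on every variety. They are known for curves whose Jacobian has finite Tate-Shafarevich group \cite{Saito}, for conic bundles over $\PP^1$ \cite{Salberger}, and for many fibrations and homogeneous spaces \cite{HW16,HW20}. For recent work on rationally connected varieties see \cite{TX}. Each of these results depends on special geometry. For curves, the input is the following hypothesis.

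\medskip
\noindent$(\ast)$\quad \emph{For every abelian variety $A$ over a number field $K$ and every prime $p$, the group $\Sha(K,A)[p^\infty]$ is finite.}
\medskip

Creutz \cite[Theorem 5]{Creutz} proved that $(\ast)$ holds exactly when the Brauer-Manin obstruction explains every failure of the Hasse principle on torsors under abelian varieties. We show that this statement about abelian varieties has consequences for zero-cycles on arbitrary simply connected varieties, although their Albanese varieties are trivial.

\begin{Theorem}\label{thm:main}
Assume $(\ast)$. Let $X_1,\dots,X_r$ be varieties over $k$ of local index $1$ with $\HH^1_{\textup{\'et}}(\overline{X}_i,\Q/\Z)=0$. Then the projections induce a surjection
\[
\CH_0(X_1\times\dots\times X_r)\longrightarrow \Bigl\{(z_i)\in\bigoplus_{i=1}^r\CH_0(X_i) : \deg z_1=\dots=\deg z_r\Bigr\}.
\]
\end{Theorem}

The geometric hypothesis holds for rationally connected varieties, for K3 surfaces, and for complete intersections of dimension at least $2$ and any degree.

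\begin{Corollary}\label{cor:norm}
Assume $(\ast)$, and let $X$ and $Y$ satisfy the hypotheses of Theorem~\ref{thm:main}. Every zero-cycle on $X$ of degree divisible by $\ind Y$ is rationally equivalent to a cycle supported on closed points $P$ with $Y(k(P))\neq\emptyset$.
\end{Corollary}

Kato and Saito \cite[Theorem 4]{KS} proved that, when $Y$ has local index $1$, the group $k^\times$ is generated by norms from the finite extensions over which $Y$ has a point (see also \cite{Wittenberg}). Corollary~\ref{cor:norm} is the corresponding statement with a Chow group in place of $k^\times$.

\begin{Corollary}\label{cor:index}
Under the hypotheses of Theorem~\ref{thm:main},
\[
\ind(X_1\times\dots\times X_r)=\lcm(\ind X_1,\dots,\ind X_r).
\]
If the Brauer-Manin obstruction is the only obstruction to the existence of a zero-cycle of degree $d$ on each $X_i$, then the same is true of the product.
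\end{Corollary}

For instance, any finite collection of locally soluble K3 surfaces of degree $2$ has a product of index at most $2$. Taking external products of cycles gives only the bound $2^r$.

These results fall short of the conjectures above. In particular, they do not produce a zero-cycle of degree $1$ on an individual $X_i$. On the other hand, Theorem~\ref{thm:main} gives an equality in the global Chow groups, whereas the conjectures concern congruences in the local ones.

We deduce Theorem~\ref{thm:main} from a statement about curves. It involves a monodromy condition, \emph{admissibility}, which is defined in Section~\ref{sec:notation}.

\begin{Theorem}\label{thm:curves}
Assume $(\ast)$ and let $\ell$ be a prime. Let $C_1,\dots,C_r$ be curves over $k$ of local index $1$ whose Jacobians form a $\{2,\ell\}$-admissible family. Let $D_i\in\Pic C_i$ have degree divisible by $\ell$. Then there are an extension $K/k$ of degree prime to $\ell$ and a cyclic extension $E/K$ of degree $\ell$ such that every $(D_i)_K$ is a norm from $\Pic (C_i)_E$.
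\end{Theorem}

The field $E$ is supplied by the next result, which is unconditional. The group $\Sel(A,\chi)$ in its statement is the Selmer group of the twist of $A$ by $\chi$, also defined in Section~\ref{sec:notation}.

\begin{Theorem}\label{thm:selmer}
Let $A_1,\dots,A_r$ be an $\{\ell\}$-admissible family over $k$ with marked places $w_1,\dots,w_r$, and let $\xi_i\in\Sel_\ell(k,A_i)$ be nonzero. If $\ell=2$, put $K=k$. If $\ell$ is odd, let $K/k$ be a quadratic extension, unramified at the $w_i$, such that each $\Sel_\ell(K,A_i)$ has odd dimension. Then there is a nonzero dihedral character $\chi\colon G_K\to\Z/\ell$ with $\Sel(A_i,\chi)=\F_\ell\,\xi_i$ for all $i$.
\end{Theorem}

The idea of shrinking a Selmer group until finiteness of $\Sha$ forces a given class to come from a rational point is due to Swinnerton-Dyer. For $\ell=2$, Theorem~\ref{thm:selmer} is a variant of the arguments on Kummer varieties in \cite{SSD,HS}, which are the closest earlier work. The dihedral twists, their duality, and the method of changing one local condition at a time are due to Mazur and Rubin \cite{MR07,MR10}. Quadratic twists are applied to zero-cycles on products of hyperelliptic curves in \cite{CTSS}. What we add is simultaneous control of dihedral twists, and a descent on the degree which carries the method over to varieties that have no twists of their own.

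\section{Admissible families and their twists}\label{sec:notation}

Let $\mathcal P$ be a finite set of primes. Let $A_1,\dots,A_r$ be nonzero abelian varieties over $k$, each with a principal polarization given by a symmetric line bundle defined over $k$. We call the family \defi{$\mathcal P$-admissible} if there are distinct finite places $w_1,\dots,w_r$ of $k$, not above $\mathcal P$, with the properties below. We call the $w_i$ the \defi{marked places}, and write $N_i\subset G_k$ for the closed subgroup generated by all inertia groups above $w_i$. It is normal in $G_k$.
\begin{enumerate}
\item[(A1)] The N\'eron model of $A_i$ has connected special fibre at $w_i$, and $A_j$ has good reduction at $w_i$ for $j\ne i$.
\item[(A2)] For $p\in\mathcal P$, the image of an inertia group above $w_i$ in $\Sp(A_i[p])$ is generated by a transvection.
\item[(A3)] For $p\in\mathcal P$, the image $\Gamma$ of $N_i$ in $\Sp(A_i[p])$ acts absolutely irreducibly, and $\HH^1(\Gamma,A_i[p])=0$.
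\end{enumerate}
A subfamily of an admissible family is admissible.

Fix $\ell\in\mathcal P$. If $\ell=2$, put $K=k$. If $\ell$ is odd, let $K/k$ be a quadratic extension unramified at the marked places, with nontrivial automorphism $c$. A character $\chi\in\Hom(G_K,\Z/\ell)$ is \defi{dihedral} if it is unramified above the marked places and, when $\ell$ is odd, satisfies $\chi^c=-\chi$.

Let $A$ be one of the $A_i$ and put $M=A[\ell]$. Suppose that $\chi\neq 0$ cuts out $E/K$, and let $\sigma$ generate $\Gal(E/K)$. The \defi{twist} of $A$ by $\chi$ is the abelian variety
\[
A_\chi=\ker\bigl(N\colon\Res_{E/K}A_E\to A_K\bigr).
\]
It has an action of $\Z[\zeta_\ell]$ through $\sigma$. With $\pi=\sigma-1$, the diagonal embedding identifies $M$ with $A_\chi[\pi]$. For a place $v$ of $K$ put
\[
L_v(\chi)=\ker\bigl(\HH^1(K_v,M)\to\HH^1(K_v,A_\chi)\bigr),
\]
and let $L_v(0)$ be the image of the Kummer map $\delta\colon A(K_v)/\ell\to\HH^1(K_v,M)$. The group $L_v(\chi)$ depends only on the algebra $E\otimes K_v$. Define
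\[
\Sel(A,\chi)=\{s\in\HH^1(K,M): s_v\in L_v(\chi)\text{ for all }v\}.
\]
Then $\Sel(A,0)=\Sel_\ell(K,A)$. For $\chi\ne0$ there is an exact sequence
\begin{equation}\label{eq:descent}
0\to A_\chi(K)/\pi\to\Sel(A,\chi)\to\Sha(K,A_\chi)[\pi]\to0.
\end{equation}
If $\ell$ is odd and $\chi$ is dihedral, then $c$ acts on $\Sel(A,\chi)$, and we write $\Sel(A,\chi)^\pm$ for the eigenspaces. If $\ell=2$ we use only the sign $+$, and put $\Sel(A,\chi)^+=\Sel(A,\chi)$.

We use local and global duality in the following form.
\begin{enumerate}
\item[(D)] Each $\HH^1(K_v,M)$ has a nondegenerate quadratic form, independent of $\chi$, whose bilinear form is the local Tate pairing. Each $L_v(\chi)$ is \defi{Lagrangian}, that is, isotropic and equal to its own annihilator. If the conditions defining $\Sel(A,\chi)$ are dropped at a finite set $Q$ of finite places, the resulting group has Lagrangian image in $\bigoplus_{v\in Q}\HH^1(K_v,M)$.
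\end{enumerate}
For odd $\ell$ the form is half the cup square, and (D) is Tate and Poitou-Tate duality applied to the polarization $A_\chi\to A_\chi/M\simeq A_\chi^\vee$; see \cite{MR07}. For $\ell=2$ it is the form of Poonen and Rains \cite[\S4]{PR}, defined by the theta group of $\mathcal L^{2}$, where $\mathcal L$ is the given symmetric bundle. All sections of $\mathcal L^2$ are even, so $-1$ acts trivially on this theta group. Hence the form is unchanged by quadratic twisting.

\section{Four lemmas}

We keep the notation of Section~\ref{sec:notation}, and put $M_i=A_i[\ell]$.

\begin{Lemma}\label{lem:local}
Let $v$ be a place of $K$.
\begin{enumerate}
\item We have $L_v(\chi)=L_v(0)$ if $\chi$ is trivial at $v$. The same holds if $v$ is finite, $\chi$ is unramified at $v$, and the N\'eron model of $A$ has connected special fibre at $v$.
\item If $v\nmid\ell$ is a finite place of good reduction at which $\chi$ ramifies, then $L_v(\chi)\cap L_v(0)=0$.
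\end{enumerate}
\end{Lemma}

\begin{proof}
For $P\in A(K_v)$, the pushout of the $M$-torsor $[\ell]^{-1}(P)$ along $M\to A_\chi$ is the fibre $N^{-1}(P)$. So $\delta(P)\in L_v(\chi)$ if and only if $P$ is a norm from $A(E\otimes K_v)$.

In case (1) the norm is surjective. This is clear if $v$ splits, and otherwise follows from Lang's theorem and Hensel's lemma. Thus $L_v(0)\subset L_v(\chi)$, and equality holds because both are Lagrangian. In case (2) the norm induces multiplication by $\ell$ on the special fibre, and the kernel of reduction is $\ell$-divisible. So every norm lies in $\ell A(K_v)$.
\end{proof}

\begin{Lemma}\label{lem:element}
Fix $i$, a finite subspace $V\subset\HH^1(K,M_i)$ and a linear form $f\colon V\to\F_\ell$. There is an element $\gamma\in N_1\cdots N_r\subset G_K$ such that
\begin{enumerate}
\item $M_j/(\gamma-1)=0$ for $j\neq i$, and
\item there is an isomorphism $M_i/(\gamma-1)\simeq\F_\ell$ taking $s(\gamma)$ to $f(s)$ for all $s\in V$.
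\end{enumerate}
\end{Lemma}

\begin{proof}
The image $\Gamma_j$ of $N_j$ in $\Sp(M_j)$ is irreducible and generated by transvections. It therefore contains transvections $t_1,\dots,t_n$ whose directions $e_1,\dots,e_n$ form a basis of $M_j$. By independence of the directions, the fixed space of $t_1\cdots t_m$ is $\langle e_1,\dots,e_m\rangle^\perp$. Taking $m=n$ for $j\neq i$, we obtain $\gamma_j\in N_j$ with $M_j/(\gamma_j-1)=0$. Taking $m=n-1$ for $j=i$, we obtain $\gamma_i\in N_i$ with $M_i/(\gamma_i-1)\simeq\F_\ell$.

Let $N_i^0=\ker(N_i\to\Gamma_i)$. We have $M_i^{N_i}=0$ and $\HH^1(\Gamma_i,M_i)=0$. Two applications of inflation-restriction show that
\[
\HH^1(K,M_i)\to\Hom_{N_i}(N_i^0,M_i)
\]
is injective. Since $M_i$ is absolutely irreducible, a basis of $V$ then defines a surjection $N_i^0\to M_i^{\dim V}$. After multiplying $\gamma_i$ by an element of $N_i^0$, we may thus assume that it satisfies (2).

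For $j\neq j'$ the group $N_j$ acts trivially on $M_{j'}$, by (A1). So $\gamma=\gamma_i\prod_{j\ne i}\gamma_j$ acts on each $M_j$ as $\gamma_j$ does. A further multiplication by an element of $N_i^0$ corrects the values $s(\gamma)$, if necessary, without changing these actions.
\end{proof}

The next lemma is the basic move. It alters the Selmer group of one member of the family and leaves the others as they were.

\begin{Lemma}\label{lem:move}
Let $\chi$ be a dihedral character, possibly zero. Fix $i$ and, for each sign $\epsilon$, a linear form $f^\epsilon$ on $\Sel(A_i,\chi)^\epsilon$. There is a nonzero dihedral character $\chi'$ such that
\begin{enumerate}
\item $\Sel(A_j,\chi')=\Sel(A_j,\chi)$ for $j\ne i$;
\item if $f^\epsilon\neq0$, then $\Sel(A_i,\chi')^\epsilon=\ker f^\epsilon$;
\item if $f^\epsilon=0$, then $\Sel(A_i,\chi')^\epsilon$ contains $\Sel(A_i,\chi)^\epsilon$ with codimension $1$.
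\end{enumerate}
\end{Lemma}

\begin{proof}
Choose a finite set $S$ of places of $k$ containing no marked place. We require it to contain the archimedean places, the places above $\ell$, the places at which $K$ or $\chi$ ramifies, and all unmarked places of bad reduction of the $A_j$. We also require $\Pic\OO_{K,S}=0$. The field
\[
K_1=K\bigl(\mu_\ell,(\OO_{K,S}^\times)^{1/\ell}\bigr)
\]
is Galois over $k$ and unramified at the marked places. So it is fixed by every $N_j$.

Apply Lemma~\ref{lem:element} to $V=\Sel(A_i,\chi)$ and $f=\bigoplus_\epsilon f^\epsilon$. Take a finite Galois extension of $k$ which contains $K_1$ and splits the $M_j$ and the classes in $V$. By Chebotarev's theorem there is an unmarked place $q\notin S$ of $k$ with a Frobenius element equal to $\gamma$ in this extension. Then $q$ splits completely in $K_1$. Let $\q$ be the corresponding place of $K$.

Since $\Pic\OO_{K,S}=0$, the quotient of the id\`ele class group of $K$ by $\prod_{v\mid S}K_v^\times\times\prod_{v\nmid S,\,v\neq\q}\OO_v^\times$ is the quotient of $\OO_\q^\times$ by the image of $\OO_{K,S}^\times$. The residue field at $\q$ contains $\mu_\ell$, and all $S$-units are $\ell$-th powers in it. Class field theory thus gives $\psi\in\Hom(G_K,\Z/\ell)$ which ramifies exactly at $\q$ and is trivial above $S$. Put
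\[
\chi'=\chi+\psi\quad(\ell=2),\qquad \chi'=\chi+\psi-\psi^c\quad(\ell\text{ odd}).
\]
This character is dihedral and ramifies at every place above $q$. By Lemma~\ref{lem:local}(1) and (A1), the characters $\chi$ and $\chi'$ define the same local conditions for every $A_j$ away from $q$. For $j\neq i$ the module $M_j$ has no invariants at the places above $q$. By local duality and the Euler characteristic formula, its first cohomology vanishes there. This proves (1).

The same formula shows that $H=\HH^1(K_\q,M_i)$ has dimension $2$. By (D) and Lemma~\ref{lem:local}, the lines $L=L_\q(\chi)$ and $L'=L_\q(\chi')$ are distinct and isotropic. So $H$ is a hyperbolic plane and these are its only isotropic lines. The line $L$ is the unramified subgroup $M_i/(\gamma-1)$. Hence localization at $\q$ is given on $\Sel(A_i,\chi)^\epsilon$ by $f^\epsilon$.

Let $R$ be the group obtained from $\Sel(A_i,\chi)$ by dropping the conditions above $q$. We claim that the image of $R^\epsilon$ in $H$ is an isotropic line. For $\ell=2$ this is (D). For odd $\ell$, the space $H\oplus\HH^1(K_{\q^c},M_i)$ is the orthogonal sum of its two $c$-eigenspaces. Each projects isomorphically to $H$, preserving the form up to a factor $2$. The image of $R$ is Lagrangian and $c$-stable, so it meets each eigenspace in a Lagrangian. This proves the claim.

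Now $\Sel(A_i,\chi)^\epsilon$ and $\Sel(A_i,\chi')^\epsilon$ are the inverse images of $L$ and $L'$ in $R^\epsilon$. If $f^\epsilon\neq0$, the image of $R^\epsilon$ is $L$, which gives (2). If $f^\epsilon=0$, the image cannot be $L$. It is therefore $L'$, which gives (3).
\end{proof}

For odd $\ell$ the following is a case of the results in \cite[Appendix A]{MR07}. We include the short argument.

\begin{Lemma}\label{lem:sha}
Assume $(\ast)$. If $\chi$ is a nonzero dihedral character and $\dim\Sel(A,\chi)\le1$, then $\Sha(K,A_\chi)[\ell^\infty]=0$.
\end{Lemma}

\begin{proof}
By $(\ast)$ and \eqref{eq:descent}, the group $T=\Sha(K,A_\chi)[\ell^\infty]$ is a finite cyclic module over the discrete valuation ring $\Z_\ell[\zeta_\ell]$.

Suppose $\ell=2$. The symmetric bundle on $A$ descends to the quadratic twist $A_\chi$. So the Cassels-Tate pairing on $T$ is perfect and alternating \cite{PS}, and $T=0$.

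Suppose $\ell$ is odd. The polarization $\lambda\colon A_\chi\to A_\chi^\vee$ induced from $\Res_{E/K}A_E$ has kernel $M$. So $\lambda=\mu\circ(\sigma-\sigma^{-1})$ for an isomorphism $\mu$. The Rosati involution inverts $\sigma$, whence $\mu^\vee=-\mu$. By the antisymmetry of the Cassels-Tate pairing under duality \cite{Flach}, the pairing $(x,y)=\langle x,\mu y\rangle$ on $T$ is perfect, symmetric and $\sigma$-invariant.

Let $F\subset E$ have degree $\ell$ over $k$. The pair $(A_\chi,\lambda)$ descends to $k$ as the kernel of the norm on $\Res_{F/k}A_F$. This gives an action of $c$ on $T$ with $c\sigma=\sigma^{-1}c$. As $c$ changes the sign of $\mu$, we have $(cx,cy)=-(x,y)$. The perfect pairing $[x,y]=(x,cy)$ therefore satisfies
\[
[y,x]=-[x,y],\qquad[\sigma x,y]=[x,\sigma y].
\]
If $x$ generates $T$ and $a\in\Z_\ell[\zeta_\ell]$, then $[ax,x]=[x,ax]=-[ax,x]$. So the pairing vanishes, and $T=0$.
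\end{proof}

\section{Curves with admissible Jacobians}

In this section we move arbitrary zero-cycles onto curves to which Theorem~\ref{thm:curves} applies.

\begin{Proposition}\label{prop:curves}
Let $X_1,\dots,X_r$ be varieties over $k$ of local index $1$ with $\HH^1_{\textup{\'et}}(\overline X_i,\Q/\Z)=0$. Let $z_i$ be a zero-cycle on $X_i$ and let $\ell$ be a prime. After replacing $k$ by an extension of degree prime to $\ell$, there are curves $C_i$ of local index $1$, morphisms $C_i\to X_i$, and divisors $D_i$ on $C_i$ pushing forward to $z_i$, such that the Jacobians of the $C_i$ form a $\{2,\ell\}$-admissible family.
\end{Proposition}

\begin{proof}
We begin with two remarks on local solubility.

(a) \emph{A variety $V$ of local index $1$ has an adelic point over some extension of degree prime to $\ell$.} Indeed, $V(k_v)$ is empty for only finitely many $v$, none of them archimedean. For each such $v$ choose an extension $k_v'/k_v$ of degree $n_v$ prime to $\ell$ with $V(k'_v)\neq\emptyset$, and put $n=\prod n_v$. Weak approximation and Krasner's lemma give a field $k'$ of degree $n$ over $k$ with $k'\otimes k_v\simeq (k'_v)^{n/n_v}$ for these $v$.

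(b) \emph{Let $V$ have an adelic point, and let $(V_t)_{t\in\PP^1}$ be a Lefschetz pencil on $V$ whose members are all geometrically integral. There are a finite set $S_0$ of places and nonempty open sets $U_v\subset\PP^1(k_v)$, for $v\in S_0$, such that $V_t$ is smooth of local index $1$ whenever $t\in\PP^1(k)$ lies in every $U_v$.} To see this, choose $S_0$ so that the pencil extends to a flat projective family over $\PP^1_{\OO_{k,S_0}}$ with geometrically integral fibres. For $v\notin S_0$, the Lang-Weil estimates and Hensel's lemma give points on $V_t$ over all unramified extensions of $k_v$ of large degree. For $v\in S_0$, the set $V(k_v)$ is Zariski dense, and the implicit function theorem provides $U_v$.

\medskip
\emph{Step 1: reduction to surfaces.} Fix $i$ and drop it from the notation. Replacing $X$ by $X\times\PP^2$, we may assume $\dim X\geq2$. By (a) we may assume that $X$ has an adelic point.

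Suppose $\dim X\geq3$. Blow up the support of $z$ and take a Lefschetz pencil of hyperplane sections. Its members are connected, of dimension at least $2$, and have at worst isolated hypersurface singularities. So they are normal and geometrically integral. By (b) there is a smooth member $X'$ of local index $1$. By the weak Lefschetz theorem $\HH^1_{\textup{\'et}}(\overline{X'},\Q/\Z)=0$. We may take the embedding to be linear on each exceptional divisor. Then, for each $P$ in the support of $z$, the variety $X'$ has a $k(P)$-point above $P$, and so $z$ lifts to $X'$.

Repeating this for every $i$, we may assume that each $X_i$ is a surface with an adelic point. The field $k$ will not be extended again.

\medskip
\emph{Step 2: a pencil of curves.} Again drop the index $i$. Let $V$ be the blow-up of $X$ along the support of $z$, with exceptional divisor $Z$. Let $B$ be ample on $X$. For large $m$ the divisor
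\[
H=K_X+2mB-Z
\]
is very ample on $V$. A smooth curve $C\in|H|$ meets each geometric component of $Z$ once, so $z$ lifts to a divisor on $C$. Since $K_V+H=2(K_X+mB)$, the curve $C$ has a theta characteristic $\kappa$ defined over $k$. The divisor $W_{g-1}-\kappa$ then gives a symmetric line bundle over $k$ defining the principal polarization of its Jacobian. We may assume that $C$ has genus $g\geq5$.

Take a general Lefschetz pencil $(C_t)$ in $|H|$. We use Picard-Lefschetz theory over $\mathbb C$, as in \cite{Lamotke}. The vanishing cycles are conjugate up to sign, and the associated transvections generate the monodromy group. Since $\HH_1(V(\mathbb C),\Z)=0$, the vanishing cycles generate $\HH_1(C(\mathbb C),\Z)$. In particular they are nonzero, so every singular member is an irreducible curve with one node.

Let $p$ be a prime and let $\Gamma$ be the geometric monodromy group acting on $M=\HH_1(C(\mathbb C),\F_p)$. A nonzero stable subspace of $M\otimes\overline{\F}_p$ pairs nontrivially with some vanishing cycle. It therefore contains that cycle, and hence all of them. So $\Gamma$ is absolutely irreducible. We claim that
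\begin{equation}\label{eq:H1}
\HH^1(\Gamma,M)=0.
\end{equation}

For odd $p$, an irreducible subgroup of $\Sp_{2g}(\F_p)$ generated by transvections is the whole group \cite{ZS}. It contains $-1$, and \eqref{eq:H1} follows.

For $p=2$, such a subgroup is one of the following \cite{McL}: the symplectic group, an orthogonal group $\mathrm O^\pm_{2g}(\F_2)$, or a symmetric group on $2g+1$ or $2g+2$ letters whose transvections are the transpositions. Monodromy fixes $\kappa$ and so preserves a quadratic form. This excludes the symplectic group. To exclude the symmetric groups we use an idea of Beauville \cite{Beauville}. For $m$ large, $|H|$ has a member whose only singularity is of type $E_6$, and $|H|$ induces a versal deformation of it. So there are six vanishing cycles with intersection diagram $E_6$. Their intersection matrix is invertible modulo $2$, so they are independent in $M$. Hence $\Gamma$ contains a transvection that commutes with none of three distinct, pairwise commuting transvections. This is impossible for transpositions. Thus $\Gamma=\mathrm O^\pm_{2g}(\F_2)$. For $g\geq5$ the first cohomology of this group on its natural module vanishes \cite{Pollatsek,JP}, which proves \eqref{eq:H1}.

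\medskip
\emph{Step 3: specialization.} We now have a pencil $(C_{i,t})$ for each $i$. Choose a critical value $a_i\in\overline k$ of the $i$-th pencil. Choose distinct places $w_i\nmid2\ell$, outside the sets $S_0$ given by (b), at which all the pencils reduce to Lefschetz pencils on smooth surfaces, and such that $w_i$ splits completely in $k(a_i)$. Regard $a_i$ as an element of $k_{w_i}$, which we may take to be integral.

By Hilbert's irreducibility theorem with weak approximation \cite{Ekedahl}, there are $t_i\in k$ such that
\begin{enumerate}
\item $t_i$ satisfies the local conditions in (b);
\item $t_i-a_i$ is a uniformizer at $w_i$;
\item for $j\ne i$, the reduction of $t_i$ at $w_j$ is not a critical value of the $i$-th pencil;
\item for $p\in\{2,\ell\}$, the image of $G_k$ on the $p$-torsion of the Jacobian of $C_{i,t_i}$ is the full arithmetic monodromy group of the pencil.
\end{enumerate}
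Put $C_i=C_{i,t_i}$. It has local index $1$, and good reduction at $w_j$ for $j\neq i$. At $w_i$ it has a regular model whose special fibre is geometrically irreducible with one node. So the N\'eron model of its Jacobian has connected special fibre there. This is (A1).

By (2) and the Picard-Lefschetz formula, inertia at $w_i$ acts on the $p$-torsion through the group generated by the transvection in a vanishing cycle. This is (A2). By (4), the normal closure of that group in the Galois image is $\Gamma$. So (A3) follows from Step 2.
\end{proof}

\section{Proofs of the theorems}

\begin{proof}[Proof of Theorem~\ref{thm:selmer}]
Since $[K:k]$ is prime to $\ell$, we may regard $\xi_i$ as a nonzero element of $\Sel(A_i,0)^+$. Start from $\chi=0$ and apply Lemma~\ref{lem:move} repeatedly. By part (1) of that lemma we can treat the indices $i$ one after another. We always choose $f^+$ to vanish on $\xi_i$, so that $\xi_i$ stays in the Selmer group. Put $a=\dim\Sel(A_i,\chi)^+-1$.

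If $\ell=2$, one move lowers $a$ by one whenever $a>0$. So we reach $a=0$.

If $\ell$ is odd, put $b=\dim\Sel(A_i,\chi)^-$. Initially $a+b$ is even. One move lowers each positive coordinate of $(a,b)$ by one, and raises each zero coordinate by one. Such moves preserve the parity of $a+b$ and lead to a pair $(2n,0)$ or $(0,2n)$. For $n>0$, two further moves give
\[
(2n,0)\to(2n-1,1)\to(2n-2,0),
\]
and similarly for $(0,2n)$. So we reach $(0,0)$.

If no move was needed for any $i$, make one move with all $f^\epsilon=0$ and then reduce as above. This ensures that $\chi\neq0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:curves}]
Let $A_i$ be the Jacobian of $C_i$ and write $\deg D_i=\ell d_i$. The curve $C_i$ has local index $1$ over every finite extension of $k$. By the Hasse principle for Brauer groups, every rational point of its Picard scheme over such an extension is the class of a divisor.

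Consider the $A_i[\ell]$-torsor
\[
T_i=\{D\in\Pic^{d_i}_{C_i}:\ell D=D_i\},
\]
and let $\xi_i\in\HH^1(k,A_i[\ell])$ be its class. For each place $v$ there is a divisor $B_v$ of degree $d_i$ over $k_v$. Translation by $B_v$ identifies $T_i$ over $k_v$ with $[\ell]^{-1}(D_i-\ell B_v)$. So $\xi_i\in\Sel_\ell(k,A_i)$. If $\xi_i=0$, then $D_i\in\ell\Pic C_i$, and $D_i$ is a norm from any extension of degree $\ell$. We may therefore discard such indices and assume that every $\xi_i$ is nonzero.

If $\ell=2$, put $K=k$. If $\ell$ is odd, we construct $K$ as follows. Choose $e_i\in\{0,1\}$ with $e_i+\rank A_i(k)$ odd. At the prime $2$, Lemma~\ref{lem:move} lets us raise the dimension of any one Selmer group, or lower it if it is positive, without changing the others. So there is a nonzero quadratic character $\eta$ of $G_k$, unramified at the marked places, with $\dim\Sel(A_i,\eta)=e_i$ for all $i$. By (A3) the twist $(A_i)_\eta$ has no rational $2$-torsion. By Lemma~\ref{lem:sha} and \eqref{eq:descent} it has rank $e_i$.

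Let $K$ be the field cut out by $\eta$. Then $\rank A_i(K)=\rank A_i(k)+e_i$ is odd. We have $A_i(K)[\ell]=0$, because $N_i\subset G_K$. By $(\ast)$ the group $\Sha(K,A_i)[\ell^\infty]$ has a perfect alternating pairing, so $\dim\Sha(K,A_i)[\ell]$ is even. Hence $\dim\Sel_\ell(K,A_i)$ is odd.

In both cases Theorem~\ref{thm:selmer} now gives a nonzero dihedral $\chi$ with $\Sel(A_i,\chi)=\F_\ell\,\xi_i$ for all $i$. Let $E/K$ be the corresponding extension. By Lemma~\ref{lem:sha}, the class $\xi_i$ maps to zero in $\HH^1(K,(A_i)_\chi)$. The diagonal embedding identifies the pushout of $T_i$ along $A_i[\ell]\to(A_i)_\chi$ with the fibre over $D_i$ of the norm map
\[
\Res_{E/K}\Pic^{d_i}_{(C_i)_E}\longrightarrow\Pic^{\ell d_i}_{(C_i)_K}.
\]
So this fibre has a $K$-point. That point is the class of a divisor on $(C_i)_E$ with norm $(D_i)_K$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
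For a finite extension $F/k$, let $Q(F)$ be the cokernel of the map in the theorem, formed over $F$. These groups have restriction and norm maps, and restriction followed by norm is multiplication by the degree. The target of the map is generated by tuples of nonzero degree. So it suffices to prove the following for each prime $\ell$.

\medskip
\emph{If $z=(z_i)$ is a tuple over $F$ of common degree $d\neq0$, then its class in $Q(F)\otimes\Z_{(\ell)}$ is zero.}
\medskip

We use induction on the exponent of $\ell$ in $d$, for all $F$ at once. The external product $z_1\times\dots\times z_r$ projects to $d^{r-1}z$. This settles the case $\ell\nmid d$.

Suppose $\ell\mid d$. We may replace $F$ by any extension of degree prime to $\ell$. By Proposition~\ref{prop:curves} we may then assume that the $z_i$ come from divisors $D_i$ on curves satisfying the hypotheses of Theorem~\ref{thm:curves}. After another such replacement, that theorem gives an extension $E/F$ of degree $\ell$ and classes $D_i'\in\Pic(C_i)_E$ with norms $D_i$. Their images form a tuple $z'$ over $E$ of common degree $d/\ell$ whose norm is $z$. By induction $z'$ vanishes in $Q(E)\otimes\Z_{(\ell)}$. Hence $z$ vanishes in $Q(F)\otimes\Z_{(\ell)}$.
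\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:norm}]
Let $z$ be the given cycle and choose a cycle $y$ of the same degree on $Y$. By Theorem~\ref{thm:main} there is a cycle on $X\times Y$ whose projection to $X$ is rationally equivalent to $z$. It remains to arrange that each point of its support has the same residue field as its image in $X$. Here we take $\dim X>0$, as is implicit in the statement.

Place the cycle on a smooth geometrically integral curve $C\subset X\times Y$ which is birational to its image in $X$. When $\dim X\geq2$, a general complete intersection of large degree through the support has this property. Move the cycle on $C$ into the open set on which $C\to X$ is an immersion. Its image is then supported on points $P$ with $Y(k(P))\neq\emptyset$.

If $\dim X=1$, then $X\simeq\PP^1$, and classes of zero-cycles are determined by their degrees. In this case it suffices to embed each closed point in the support of $y$ into $\PP^1$.
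\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:index}]
By Theorem~\ref{thm:main}, the product has a zero-cycle of degree $d$ if and only if each factor has one. This gives the formula. A family of local zero-cycles of degree $d$ on the product that is orthogonal to its Brauer group projects to such a family on each factor. This gives the second statement.
\end{proof}

\begin{Remark}
The local hypothesis cannot be omitted. Let $X/\Q$ be simply connected, with rational points $x$ and $x'$ in different components of $X(\mathbb R)$, and let $Y$ be a conic without real points. The parity of the number of real points in each component is an invariant of rational equivalence. Every closed point of $X\times Y$ has totally imaginary residue field, so $x-x'$ is not in the image of $\CH_0(X\times Y)$.
\end{Remark}

\end{document}
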